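\documentclass[10pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\old}{\mathfrak o}
\newcommand{\new}{\mathfrak f}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\push}{\mathrm{push}}

\title{Percolation of Hard Spheres at High Activity in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the random connection model driven by a Gibbs point process with a hard core. The basic example is the hard-sphere gas, in which two spheres are adjacent if the gap between them is at most $\eps$. We prove that for every dimension $d\geq2$ and every $\eps>0$, every Gibbs measure of sufficiently high activity has an infinite cluster almost surely. In particular, percolation sets in strictly below close packing, however thin the connectivity shell is. This answers a question that goes back to Bowen, Lyons, Radin and Winkler and that was settled in the plane by Magazinov.

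The proof uses no information about densest packings. We push one sphere in a prescribed direction and show that, at high activity, the push must end in a long directed chain of near-contacts. Pushes preserve the number of particles, so their cost does not depend on the activity. An induction over a bounded number of scales turns them into connections.\\

\noindent\emph{Keywords}: hard spheres, Gibbs point process, random connection model, continuum percolation, penetrable concentric shells, sprinkling, renormalization.\\

\noindent\emph{MSC 2020}: 60K35, 82B43, 82B21, 60G55, 52C17.
\end{abstract}

\section{Introduction and main result}\label{sec:intro}

The connectedness formalism of Coniglio, De Angelis and Forlani~\cite{CDF} was designed to locate the percolation transition of an interacting fluid. Its standard test case is the gas of hard spheres surrounded by penetrable shells, in which two spheres are connected when their shells overlap~\cite{BSGW,Tor}. Jansen, Kolesnikov and Matzke~\cite{JKM} made a resummed form of these expansions rigorous for the random connection model (RCM) on a Poisson process. They ask what carries over to Gibbs point processes, and they recall the question of how the percolation transition, if there is one, is related to the thermodynamics of the fluid.

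For particles with a hard core, the existence of a percolation transition is already a problem. The density of a Poisson process can be raised at will, but that of a packing is bounded. A large activity drives the system towards the densest packings, which are unknown in most dimensions. A particle cannot be inserted where it is needed, since it would have to displace others. Removing particles is possible, but costs a power of the activity. The question whether thin shells percolate at high activity goes back to Bowen, Lyons, Radin and Winkler~\cite{BLRW}.

Let the spheres have diameter $1$, and connect two of them if their centers are at distance at most $1+\eps$. Absence of percolation at low activity is classical, see~\cite{Mur,PY,Stu}. At high activity, Stucki~\cite{Stu} proved percolation in all dimensions $d\geq 2$ for $\eps>1$; in this range a cluster cannot end without leaving room for a further sphere. In the plane, Aristoff~\cite{Ari} treated $\eps>1/2$, and Magazinov~\cite{Mag} settled the problem for all $\eps>0$ by exploiting the geometry of nearly optimal disk packings. For attractive potentials at low temperature, see~\cite{PY,Jan}. To the best of our knowledge, the case of thin shells has remained open in every dimension $d\geq3$. We settle it in all dimensions at once.\\

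We now define the model. A \emph{packing} is a set $\eta\subset\R^d$ whose points, called \emph{particles}, have mutual distances at least $1$. Let $v\colon\R^d\to\R\cup\{\infty\}$ be measurable and even, with $v(x)=\infty$ for $|x|<1$. We assume that for some $V<\infty$,
\begin{equation}\label{eq:V}
\sum_{y\in\eta\setminus\{0\}}|v(y)|\leq V\qquad\text{for every packing $\eta$ containing $0$.}
\end{equation}
The inverse temperature is absorbed into $v$. \emph{Hard spheres} correspond to $V=0$. Condition~\eqref{eq:V} also holds for square wells, and for all tails dominated by a bounded, radially decreasing, integrable function.

Let $z>0$ and let $\Lambda\subset\R^d$ be a bounded Borel set. A probability measure on packings is \emph{Gibbs in $\Lambda$} at activity $z$ if, given $\eta\setminus\Lambda$, the configuration $\eta\cap\Lambda$ has density proportional to
\[
z^{|\eta\cap\Lambda|}\exp\Big\{-\sum_{\{x,y\}\subset\eta:\ \{x,y\}\cap\Lambda\neq\varnothing}v(x-y)\Big\}
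\]
with respect to the Poisson process of intensity $1$ on $\Lambda$. It is a \emph{Gibbs measure} if it is Gibbs in every such $\Lambda$. Gibbs measures exist at every activity; see~\cite{Rue,Der} for background.

Given an even measurable \emph{connection function} $\varphi\colon\R^d\to[0,1]$, the RCM $\xi$ is the graph on $\eta$ in which each pair $\{x,y\}$ is an edge with probability $\varphi(x-y)$, independently given $\eta$. The shell model is the case $\varphi(x)=\mathbf 1\{|x|\leq1+\eps\}$.

\begin{theorem}[Percolation at high activity]\label{thm:main}
Let $d\geq2$, $\eps>0$ and $V<\infty$. There are constants $z_0,\delta,c,C\in(0,\infty)$, depending only on $d,\eps,V$, with the following property. Suppose that $v$ satisfies~\eqref{eq:V}, that $z\geq z_0$, and that $\varphi(x)\geq1-\delta$ for $1\leq|x|\leq1+\eps$. Then every Gibbs measure at activity $z$ satisfies
\begin{equation}\label{eq:main}
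\p\big(\text{no infinite cluster of $\xi$ meets }[-n,n]^d\big)\leq C\exp\{-cn^{d-1}\},\qquad n\geq1.
\end{equation}
In particular, $\xi$ has an infinite cluster almost surely.
\end{theorem}

Let $\rho_{\rm cp}$ be the largest possible number of particles per unit volume in a packing.

\begin{corollary}[Percolation below close packing]\label{cor:density}
In the setting of Theorem~\ref{thm:main}, there is $\rho_0<\rho_{\rm cp}$ such that $\xi$ has an infinite cluster almost surely under every translation-invariant Gibbs measure of density greater than $\rho_0$, whatever its activity.
\end{corollary}

We add some remarks.
\begin{itemize}
\item Theorem~\ref{thm:main} covers all Gibbs measures. It assumes neither uniqueness, nor mixing, nor translation invariance.
\item The $k$-point correlation functions are bounded by $(z\mathrm e^V)^k$. Counting paths therefore shows that there is no infinite cluster if $z\mathrm e^V\int_{|x|\geq1}\varphi(x)\,\mathrm dx<1$. So the shell model has both a non-percolating and a percolating regime for every $\eps>0$, and $z_0$ must diverge as $\eps\to0$.
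\item Some lower bound on $\varphi$ is needed. Degrees in the shell model are bounded, so keeping each of its edges with a small probability destroys percolation at all activities.
\end{itemize}

\paragraph{Outline of the paper.} Section~\ref{sec:notation} fixes the constants and bounds the cost of a local move. Section~\ref{sec:push} studies the effect of pushing one sphere. Section~\ref{sec:connections} contains the main work, an induction over scales that is valid at every activity. Theorem~\ref{thm:main} and Corollary~\ref{cor:density} are deduced in Section~\ref{sec:proof}. In Section~\ref{sec:discussion} we discuss the origin of the ideas and what is left open.

\section{Fixing notation}\label{sec:notation}

\subsection{General notation}
We write $B(x,r)$ for the closed Euclidean ball. It contains at most $(2r+1)^d$ particles. A pair or a path is \emph{inside} a set if all its particles belong to the set. Particles keep their identity when they are moved.

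Points of $\Z^d$ used in renormalization are called \emph{sites}. A set of sites is \emph{connected} if it is connected by nearest-neighbor steps, and \emph{$*$-connected} if it is connected by steps of sup-norm $1$. Distances are Euclidean unless stated otherwise.

Decreasing $\eps$ makes Theorem~\ref{thm:main} stronger, so we assume $\eps\leq8^{-d-1}$. We set
\[
h=\frac\eps2,\qquad T=\Big\lceil\frac2h\Big\rceil,\qquad\theta=\frac h{20},\qquad\alpha=\frac h{16},\qquad\alpha'=\frac{\alpha}{20\sqrt d}.
\]
Let $E$ be a finite set of unit vectors such that every unit vector is within distance $\alpha/8$ of $E$, and put
\[
J=|E|\,T,\qquad K_0=\lceil2\sqrt d/\alpha'\rceil,\qquad K=3K_0,\qquad K_1=(24K_0+1)^d.
\]
Finally, fix $\lambda_*\in(0,1/2]$ with $4\cdot9^d\lambda_*^\theta\leq1$, and let
\[
\lambda_j=\lambda_*(K_1+1)^{j-J-1},\qquad0\leq j\leq J.
\]
All of these depend only on $d$ and $\eps$. Other constants may depend on $d,\eps,V$ and on the arguments displayed. \emph{No constant depends on $z$ or on a boundary condition.}

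\subsection{Graphs and markings}
A pair of particles $\{x,y\}$ is \emph{tight} if $|x-y|\leq1+h$, and \emph{loose} if $1+h<|x-y|\leq1+2h$. It is \emph{close} if it is tight or loose. Thus the close pairs are the edges of the shell model. For a set $F$ of loose pairs, $G(F)$ denotes the graph on $\eta$ whose edges are the tight pairs and the pairs in $F$.

Let $p\colon\R^d\times\R^d\to[0,1]$ be symmetric and measurable. A \emph{marking of intensity $p$} is a random set of loose pairs that, given $\eta$, contains each loose pair $\{x,y\}$ independently with probability $p(x,y)$. Independence of markings is always understood given $\eta$. A union of independent markings is a marking, and its intensity is at most the sum of the intensities. Markings are an auxiliary device, unrelated to $\xi$.

We call $F$ \emph{$M$-sparse in $\Lambda$} if the following holds for all $n\geq M/4$: whenever $x_0,\dots,x_n$ are distinct particles in $\Lambda$ with $|x_i-x_{i-1}|<4$ for all $i$, at most $\theta n$ of the pairs $\{x_{i-1},x_i\}$ belong to $F$. For a marking $\old$ of intensity at most $\lambda_*$, a union bound gives
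\begin{equation}\label{eq:sparse}
\p(\old\text{ is not $M$-sparse in }\Lambda\mid\eta)\leq|\eta\cap\Lambda|\sum_{n\geq M/4}\big(2\cdot9^d\lambda_*^\theta\big)^n\leq|\eta\cap\Lambda|\,2^{1-M/4}.
\end{equation}

\subsection{Local moves}
A measure that is Gibbs in $\Lambda$ is also Gibbs in every Borel subset of $\Lambda$. The following lemma takes the place of the usual finite-energy property.

\begin{lemma}[The cost of a local move]\label{lem:move}
Let $m\geq2$ and let $\p$ be Gibbs in $B(y,3m)$. Let $\old$ and $\new$ be independent markings whose intensities on pairs inside this ball lie in $[\lambda_0,1/2]$ and $[0,1/2]$, respectively. Let $\mathcal E,\mathcal E'$ be events, and suppose that every configuration in $\mathcal E$ can be changed into one in $\mathcal E'$ in two steps:
\begin{enumerate}
\item[(i)] translate each particle in $B(y,2m)$ by a vector of the form $khe$ with $k\in\{0,\dots,T\}$ and $e\in E$, so that it stays in $B(y,2m)$ and the result is a packing;
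\item[(ii)] on the loose pairs inside $B(y,3m)$, choose $\old$ anew and delete $\new$.
\end{enumerate}
Then $\p(\mathcal E)\leq C(m)\,\p(\mathcal E')$.
\end{lemma}

\begin{proof}
Condition on the particles outside $B(y,2m)$, on the number $n$ of particles in this ball, and on the marks of the pairs that are not inside $B(y,3m)$. None of these pairs involves a particle in $B(y,2m)$. The $n$ positions then have a Lebesgue density that is proportional to the indicator of forming a packing times a factor in $[\mathrm e^{-Vn},\mathrm e^{Vn}]$. The activity has cancelled, and $n\leq(4m+1)^d$. Given the positions, every outcome of step (ii) has probability at least some $c(m)>0$.

Let $S$ be the set of position vectors for which some choice of the remaining marks leads to $\mathcal E$. Let $S'$ be the set of those for which some outcome of (ii) leads to $\mathcal E'$. By hypothesis, $S$ is covered by $(|E|(T+1))^n$ translates of $S'$. Comparing Lebesgue measures proves the claim.
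\end{proof}

\section{Fixing ideas: Pushing a single sphere}\label{sec:push}

We move particles in a direction $e\in E$ by multiples of $h$. For distinct particles $a,b$, let
\[
c_e(a,b)=\inf\{k\in\mathbb N_0:\ |a+(k+1)he-b|<1\}
\]
be the number of steps that $a$ can make before running into $b$. If $c_e(a,b)=k<\infty$, then $y=b-a-khe$ satisfies $|y|\geq1>|y-he|$. Hence
\begin{equation}\label{eq:arc}
|b-a-khe|<1+h\qquad\text{and}\qquad(b-a)\cdot e>h/2.
\end{equation}
The second inequality is the reason for using steps of a fixed size. An infinitesimal push can be stopped by a particle that lies almost orthogonally to $e$. A step of size $h$ can only be stopped by a particle that lies definitely ahead.

\begin{definition}[Pushing distance]
Let $F$ be a set of loose pairs and let $e\in E$. Draw a \emph{push arc} of cost $c_e(a,b)$ from $a$ to $b$ whenever this number is finite. In addition, draw \emph{pull arcs} in both directions along every edge of $G(F)$, of cost $1$ for tight pairs and of cost $0$ for pairs in $F$. Let $D_e^F(x,y)$ be the least cost of a directed path from $x$ to $y$, and set
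\[
\tau_e^F(x,r)=\min\Big\{T,\ \inf_{y\in\eta,\ |y-x|>r}D_e^F(x,y)\Big\}.
\]
Define $D_e^\push$ and $\tau_e^\push$ in the same way, using push arcs only.
\end{definition}

The number $\tau_e^F(x,r)$ belongs to $\{0,\dots,T\}$, is non-decreasing in $r$, and is at most $\tau_e^\push(x,r)$. By~\eqref{eq:arc}, arcs of cost less than $T$ have length less than $4$. Thus $\tau_e^F(x,r)$ depends only on $\eta$ and $F$ inside $B(x,r+4)$.

For $t\in\{0,\dots,T\}$, put $\psi_t(y)=\max\{t-D_e^F(x,y),0\}$. The \emph{push of $x$ by $t$ steps} moves every particle $y$ to $y+\psi_t(y)he$.

\begin{lemma}[Pushes are admissible]\label{lem:push}
If $t\leq\tau_e^F(x,r)$, then the push of $x$ by $t$ steps moves only particles in $B(x,r)$, produces a packing, and keeps all edges of $G(F)$ close. The first two assertions also hold with $D_e^\push$ and $\tau_e^\push$ in place of $D_e^F$ and $\tau_e^F$.
\end{lemma}

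\begin{proof}
The first assertion follows from the definition of $\tau$. If $k=\psi_t(a)-\psi_t(b)>0$, the triangle inequality gives $k\leq c_e(a,b)$, so $|a+khe-b|\geq1$. This proves the second. Finally, $\psi_t$ takes equal values at the two ends of a pair in $F$, and values differing by at most $1$ at the two ends of a tight pair.
\end{proof}

The next proposition is the only place where the activity has to be large. It says that no sphere can be pushed by two diameters, as this would make room for another one.

\begin{prop}[Jamming]\label{prop:jam}
Let $M\geq10$ and let $\p$ be Gibbs in $B(y,6M)$. With probability at least $1-C(M)/z$, the ball $B(y,2)$ contains a particle and
\begin{equation}\label{eq:jam}
\tau_e^\push(x,M)<T\qquad\text{for all }x\in\eta\cap B(y,2M)\text{ and all }e\in E.
\end{equation}
\end{prop}

\begin{proof}
Let $\Lambda=B(y,6M)$ and let $U$ be the volume of $\{x\in\Lambda:\dist(x,\eta)\geq1\}$. By the Georgii--Nguyen--Zessin equation and~\eqref{eq:V},
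\[
(12M+1)^d\geq\E|\eta\cap\Lambda|=z\int_\Lambda\E\Big[\mathrm e^{-\sum_{b\in\eta}v(x-b)}\Big]\mathrm dx\geq z\mathrm e^{-V}\E[U].
\]
Let $\mathcal E'$ be the event that some point of $B(y,3M)$ is at distance at least $\sqrt{1+h^2}$ from $\eta$. On $\mathcal E'$, the volume $U$ is bounded below by a positive constant, so $\p(\mathcal E')\leq C(M)/z$. If $B(y,2)$ is empty, then $\mathcal E'$ occurs. By Lemma~\ref{lem:move} with $m=2M$, it remains to show that if $\tau_e^\push(x,M)=T$ for some $x\in\eta\cap B(y,2M)$, then the push of $x$ by $T$ steps, defined with $D_e^\push$, leads to $\mathcal E'$.

Let $b\neq x$ be a particle and let $b'=b+\psi_T(b)he$ be its new position. We claim that
\begin{equation}\label{eq:channel}
|x+khe-b'|\geq1\qquad\text{for }0\leq k\leq T.
\end{equation}
If $k\geq\psi_T(b)$, this follows from $k-\psi_T(b)\leq D_e^\push(x,b)\leq c_e(x,b)$. Otherwise $\psi_T(b)>0$, so $b$ is reached from $x$ along push arcs. Then $(b-x)\cdot e>0$ by~\eqref{eq:arc}, and hence $|x+khe-b'|\geq|x-b|\geq1$.

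At most $7^d$ of the points $b'$ lie in $B(x,3)$. For each of them, at most two integers $k$ satisfy $|(x+khe-b')\cdot e|<h$. Since $\lfloor1/\eps\rfloor>2\cdot7^d$, some $k\in\{1,\dots,\lfloor1/\eps\rfloor\}$ is excluded by none of them. Put $x'=x+khe$. For $b'\in B(x,3)$, apply~\eqref{eq:channel} to $k-1$ and $k+1$ to obtain
\[
|x'-b'|^2\geq1+2h\,|(x'-b')\cdot e|-h^2\geq1+h^2.
\]
Since $|x'-x|\leq1/2$ and $Th\geq2$, all other particles, including the pushed particle $x$, are at distance at least $3/2$ from $x'$. So $\mathcal E'$ occurs.
\end{proof}

We will choose scales $M_0<M_1<\dots<M_J$ in Section~\ref{sec:connections}.

\begin{definition}[Free and stuck particles]
Let $1\leq j\leq J$. A particle $x$ is \emph{$j$-free} for $F$ if
\[
\tau_e^F(x,M_{j-1})=\tau_e^F(x,M_j)<T\qquad\text{for all }e\in E.
\]
It is \emph{$j$-stuck} for $F$ if it is not $i$-free for $F$ for any $i\in\{1,\dots,j\}$. Every particle is $0$-stuck.
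\end{definition}

\begin{observation}[Some scale is free]\label{obs:pigeon}
If $\tau_e^\push(x,M_J)<T$ for all $e\in E$, then there is no $F$ for which $x$ is $J$-stuck.
\end{observation}

\begin{proof}
Otherwise the integers $\sum_{e\in E}\tau_e^F(x,M_j)$, $0\leq j\leq J$, would be strictly increasing. They lie between $0$ and $|E|(T-1)<J$, which is impossible.
\end{proof}

At a free particle, a move on the smaller scale creates a connection on the larger scale.

\begin{lemma}[Short pushes make long connections]\label{lem:long}
Let $M\geq\max\{m,4T/\theta\}$. Suppose that $t=\tau_e^F(x,m)=\tau_e^F(x,M)<T$ and that $F$ is $M$-sparse in $B(x,M+4)$. Then there is a particle $w$ with
\[
M<|w-x|\leq M+4,\qquad(w-x)\cdot e\geq\alpha M,
\]
and a path from $x$ to $w$ inside $B(x,M+4)$, each of whose pairs is of one of two kinds. Either it is an edge of $G(F)$, or it lies inside $B(x,m+4)$ and is tight after the push of $x$ by $t$ steps.
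\end{lemma}

\begin{proof}
Take a self-avoiding directed path of the minimal cost $t$ from $x$ to the complement of $B(x,M)$, stopped at its first particle $w$ outside this ball. It has $n\geq M/4$ arcs, each of length less than $4$. At most $T+\theta n\leq2\theta n$ of them are pull arcs, and these have length at most $2$. By~\eqref{eq:arc},
\[
(w-x)\cdot e\geq\frac{hn}2-\Big(2+\frac h2\Big)2\theta n\geq\frac{hn}4\geq\alpha M.
\]
Pull arcs are edges of $G(F)$, and so are push arcs of cost $0$, by~\eqref{eq:arc}. By minimality, $\psi_t(a)-\psi_t(b)$ equals the cost of the arc for every arc $(a,b)$ of the path. If it is a push arc of positive cost, then $\psi_t(a)>0$, so $a\in B(x,m)$. By~\eqref{eq:arc}, this pair is tight after the push.
\end{proof}

\section{From pushes to connections}\label{sec:connections}

\subsection{Motivation and rough outline}
Pushing a $j$-free particle has a cost that depends only on $M_{j-1}$, and it extends a cluster by a distance of order $M_j$ in a prescribed direction. We may choose $M_j$ much larger than any function of this cost. A large cluster with many $j$-free particles should therefore grow in all directions.

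The difficulty is that the free scale depends on the particle. For any fixed $j$, a cluster might be enclosed by a wall of particles that are not $j$-free. We prove by induction on $j$ that, with high probability, \emph{a large cluster either grows in all directions on scale $M_j$ or reaches a $j$-stuck particle}. In the induction step, growth on scale $M_{j-1}$ either covers a distance of order $M_j$ or is halted at many $(j-1)$-stuck particles. If one of these is not $j$-free, it is $j$-stuck. If all are $j$-free, they provide many opportunities for a push. At $j=J$ and high activity there are no stuck particles, and only growth remains.

A push must not break the loose pairs that the cluster has used so far. This is why the pairs in $F$ are moved rigidly. Rigid pairs can drag the chain of Lemma~\ref{lem:long} backwards, so we only use loose pairs that carry a rare mark. The marks also serve as a sprinkling parameter.

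\subsection{Bridges and sprinkling}
Let $\Lambda$ be a bounded Borel set, let $A,A'\subset\Lambda$ be Borel sets, and let $m\geq2$.

\begin{definition}[Bridges]\label{def:bridge}
Let $H$ be a set of close pairs inside $\Lambda$. A point $y\in\Z^d$ with $B(y,3m)\subset\Lambda\setminus(A\cup A')$ is a \emph{bridge} for $H$ if there are $e\in E$, $t\leq T$ and packings $\eta=\eta_0,\eta_1,\dots,\eta_t$ such that
\begin{enumerate}
\item[(a)] $\eta_i$ arises from $\eta_{i-1}$ by translating some particles by $he$, and these lie in $B(y,2m)$ before and after the translation;
\item[(b)] the pairs in $H$ are close in every $\eta_i$;
\item[(c)] in $\eta_t$, a particle in $A$ is joined to a particle in $A'$ by a path of pairs in $H$ and close pairs inside $B(y,3m)$.
\end{enumerate}
Given a marking $\old$, let $\mathcal B_k$ be the event that some set $H$ of edges of $G(\old)$ inside $\Lambda$ has $k$ bridges whose balls $B(y,3m)$ are disjoint.
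\end{definition}

\begin{prop}[Many bridges force a connection]\label{prop:sprinkle}
Let $\p$ be Gibbs in $\Lambda$. Let $\old$ be a marking with intensity in $[\lambda_0,1/2]$ on pairs inside $\Lambda$, and let $\new$ be an independent marking of constant intensity $\lambda\in[\lambda_0,1/2]$. There is $\kappa=\kappa(m)>0$, independent of $\Lambda,A,A'$ and the intensities, such that for all $N$,
\[
\p\big(\mathcal B_N\text{ occurs, but no path of $G(\old\cup\new)$ inside $\Lambda$ joins $A$ to }A'\big)\leq2\mathrm e^{-\kappa N}.
\]
\end{prop}

\begin{proof}
Let $\new$ have intensity $s\in[0,\lambda]$. Write $\mathcal D$ for the event that there is no path as in the statement, and put $f_k(s)=\p(\mathcal B_k\cap\mathcal D)$. On $\mathcal D$, call a loose pair inside $\Lambda$ \emph{pivotal} if adding it to the graph creates such a path. The event $\mathcal B_k$ does not depend on $\new$. Russo's formula, applied given $\eta$ and $\old$, therefore yields
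\begin{equation}\label{eq:russo}
-f_k'(s)\geq\E\big[\mathbf 1_{\mathcal B_k\cap\mathcal D}\cdot\#\{\text{pivotal pairs}\}\big].
\end{equation}

Let $\mathcal E_y$ be the event that $\mathcal D$ occurs and that $y$ is one of $k$ bridges witnessing $\mathcal B_k$. Let $\mathcal E_y'$ be the event that $\mathcal B_{k-1}\cap\mathcal D$ occurs and that there is a pivotal pair inside $B(y,3m)$. We show that Lemma~\ref{lem:move} applies to these two events.

Take a configuration in $\mathcal E_y$, with $H$ and $\eta_0,\dots,\eta_t$ as in Definition~\ref{def:bridge}. Call a pair \emph{local} if it is inside $B(y,3m)$. Let $O$ be the set of non-local edges of $G(\old\cup\new)$ inside $\Lambda$. These are not affected by the moves, and no non-local pair becomes close. Say that a set $X$ of local pairs \emph{connects} if $O\cup X$ contains a path from $A$ to $A'$. Let $X_i$ be the set of local pairs that are close in $\eta_i$. Let $X_i^-\subset X_i$ consist of the local pairs that are tight in $\eta_i$ or belong to $H$.

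The set $X_t$ connects. Let $i$ be the first index for which $X_i$ connects. Then $X_i^-$ does not connect. For $i=0$, this holds because $\mathcal D$ occurs. For $i\geq1$, it holds because one step changes distances by at most $h$, so that $X_i^-\subset X_{i-1}$. Adding the pairs of $X_i\setminus X_i^-$ one at a time, we find a set $X$ with $X_i^-\subset X\subset X_i$ that does not connect, but that connects once one more loose pair of $\eta_i$ is added.

Replace $\eta$ by $\eta_i$. Among the local pairs, let $\old$ consist of the loose pairs in $X$, and delete $\new$. Now $\mathcal D$ occurs and there is a local pivotal pair. All pairs in $H$ are still edges of $G(\old)$. The other $k-1$ bridges for $H$ remain bridges, since their balls have not been touched. So the new configuration is in $\mathcal E'_y$.

A pair lies inside at most $(6m+1)^d$ of the balls $B(y,3m)$, $y\in\Z^d$. By Lemma~\ref{lem:move} and~\eqref{eq:russo}, there is $C_1=C_1(m)\geq1$ with
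\[
kf_k(s)\leq\sum_y\p(\mathcal E_y)\leq C(m)\sum_y\p(\mathcal E'_y)\leq-C_1f_{k-1}'(s).
\]
Since $f_k$ is non-increasing, integration gives $f_k(s+\Delta)\leq\frac{C_1}{k\Delta}f_{k-1}(s)$. Let $r=\lfloor N\lambda/(4C_1)\rfloor$. If $r\geq1$, apply this bound $r$ times with $\Delta=\lambda/r$ and $k=N,\dots,N-r+1$. Each factor is at most $1/2$. Hence $f_N(\lambda)\leq2^{-r}$, which is also true for $r=0$.
\end{proof}

\subsection{Good sites}
At \emph{level} $j$, let $\ell_j=M_j/K_0$. To a site $u\in\Z^d$ we attach the \emph{cell} $Q_u=\ell_j(u+[0,1)^d)$ and the \emph{window} $\hat Q_u=B(\ell_ju,6M_j)$. A window meets at most $K_1$ windows of its level, including itself. We take $M_0=10K_0$, so that $\ell_j\geq10$ for all $j$.

\begin{definition}[Good sites]\label{def:good}
Let $\old$ and $\new$ be sets of loose pairs. The site $u$ is \emph{$j$-good} for $(\old,\new)$ if the following holds for every set $F\subset\old$ of pairs inside $\hat Q_u$ and every particle $b\in Q_u$ from which a path of $G(F)$ leaves $B(b,\alpha M_j/4)$. There is a set $F'$ of pairs inside $\hat Q_u$, with $F\subset F'\subset\old\cup\new$, such that the set $\mathcal C$ of particles joined to $b$ by a path of $G(F')$ inside $\hat Q_u$ has at least one of two properties:
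\begin{enumerate}
\item[(S)] $\mathcal C$ contains a particle in $B(b,M_j)$ that is $j$-stuck for $F'$;
\item[(G)] for every unit vector $\nu$, there is $w\in\mathcal C$ with $|w-b|\leq2M_j$ and $(w-b)\cdot\nu\geq\alpha'M_j$.
\end{enumerate}
\end{definition}

This property depends only on the particles and pairs inside $\hat Q_u$, and it is increasing in $\new$.

We need two standard tools. In the first, each site $u$ of a fixed level comes with an event ``$u$ fails''. It is determined by the particles in $\hat Q_u$ and by conditionally independent variables, such as marks, attached to the pairs inside $\hat Q_u$. A site is \emph{exposed} if it lies within distance $K^2+2$ of a failing site.

\begin{lemma}[Peierls bound]\label{lem:peierls}
There is $\delta_0=\delta_0(d,\eps)>0$ with the following property. Suppose that each site $u$ fails with probability at most $\delta_0$ under every measure that is Gibbs in $\hat Q_u$. Let $\p$ be Gibbs in all the windows concerned. Then the probability that a given site belongs to a $*$-connected set of $k$ sites, at least half of which are exposed, is at most $2^{-k}$.
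\end{lemma}

\begin{proof}
There are at most $(\mathrm e3^d)^k$ such sets $Y$, and at most $2^k$ choices for the exposed subset. From it we can select at least $k/C$ sites at mutual distances greater than $2(K^2+2)+12K_0$, where $C=C(d,\eps)$. Each has a failing site nearby, for which there are at most $C$ choices, and these failing sites have disjoint windows. Conditioning successively on the complement of each window bounds the total probability by $(2\mathrm e3^d)^k(C\delta_0)^{k/C}$. Take $\delta_0$ small.
\end{proof}

The second tool is the connectivity of boundaries, with the proof of~\cite{Tim}. A \emph{boundary edge} of a set of sites is a nearest-neighbor edge with exactly one endpoint in the set.

\begin{lemma}[Separation]\label{lem:sep}
Let $\Pi\subset\Z^d$ be a cube and let $\mathcal A\subset\Z^d$. Let $A_0\subset\Pi\cap\mathcal A$ and $A_1\subset\Pi\setminus\mathcal A$ be non-empty and connected. Then there is a $*$-connected set $Y\subset\Pi$ of endpoints of boundary edges of $\mathcal A$ that meets every nearest-neighbor path in $\Pi$ from $A_0$ to $A_1$.
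\end{lemma}

\begin{proof}
Group the boundary edges in $\Pi$ into classes, generated by the relation of lying in a common unit square of $\Pi$. Every unit square contains an even number of edges of each class. Unit squares generate all cycles in $\Pi$ modulo $2$, and paths in $A_0$ or $A_1$ use no boundary edge. Hence the parity of the number of crossings of a class is the same for all paths from $A_0$ to $A_1$. The total number of crossings is odd, so it is odd for some class. Let $Y$ be the set of its endpoints.
\end{proof}

Set $\delta_1=2^{-K_1-1}\delta_0$. The main result of this section holds at every activity.

\begin{prop}[Growth or a stuck particle]\label{prop:good}
There are scales $M_0<M_1<\dots<M_J$, depending only on $d,\eps,V$, such that the following holds for $0\leq j\leq J$, every site $u$ and every $z>0$. Let $\p$ be Gibbs in the level-$j$ window $\hat Q_u$. Let $\old$ and $\new$ be independent markings whose intensities on pairs inside $\hat Q_u$ lie in $[\lambda_0,\lambda_*-\lambda_j]$ and equal $\lambda_j$, respectively. Then
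\[
\p\big(u\text{ is not $j$-good for }(\old,\new)\big)\leq\delta_1.
\]
\end{prop}

\subsection{Exploring good sites}\label{sec:explore}
Fix a level $j$ at which Proposition~\ref{prop:good} holds. Let $\old$ be a marking with intensity in $[\lambda_0,\lambda_*-K_1\lambda_j]$. For each site $u$, let $\new_u$ be a marking with intensity $\lambda_j$ on the pairs inside $\hat Q_u$ and intensity $0$ elsewhere. Take all these markings independent. Call $u$ \emph{reliable} if it is $j$-good for
\[
\Big(\old\cup\bigcup_{u'\in S}\new_{u'},\ \new_u\Big)\qquad\text{for every }S\subset\Z^d\setminus\{u\}.
\]
Only the sites $u'$ whose windows meet $\hat Q_u$ matter. By Proposition~\ref{prop:good}, under every measure that is Gibbs in $\hat Q_u$,
\begin{equation}\label{eq:reliable}
\p(u\text{ is not reliable})\leq2^{K_1}\delta_1=\delta_0/2.
\end{equation}
The next lemma is deterministic.

\begin{lemma}[Exploration]\label{lem:explore}
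Let $\mathcal U$ be a finite set of reliable sites and let $F\subset\old$. Let $W$ be a finite set of particles whose clusters in $G(F)$ have diameter greater than $\alpha M_j/2$. Then there are a set of pairs $F^*$ with $F\subset F^*\subset\old\cup\bigcup_u\new_u$, a finite set of particles $W^*\supset W$, and a subset $Z\subset W^*$ such that:
\begin{enumerate}
\item[(a)] Every pair in $F^*\setminus F$ lies inside a window $\hat Q_u$ with $u\in\mathcal U$. Every particle in $W^*$ is joined to $W$ by a path of $G(F^*)$, each edge of which lies inside such a window.
\item[(b)] The particles in $Z$ are $j$-stuck for $F^*$ and more than $16M_j$ apart. Each is within distance $2M_j$ of $\ell_ju$ for some $u\in\mathcal U$.
\item[(c)] Let $\mathcal R$ be the set of sites whose cells meet $W^*$, and let $\mathcal A$ be the set of sites within distance $K^2$ of $\mathcal R$. Each endpoint of a boundary edge of $\mathcal A$ is within distance $K^2+2$ of a site $u\in\mathcal R$ such that $u\notin\mathcal U$ or $\dist(\ell_ju,Z)\leq22M_j$.
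\end{enumerate}
\end{lemma}

\begin{proof}
Start with $F^*=F$, $W^*=W$ and $Z=\varnothing$. We process sites one at a time, and call some of them \emph{blocked}. As long as possible, choose an unprocessed site $u\in\mathcal U$ whose cell contains a particle $b\in W^*$, and whose distance from all blocked sites exceeds $20K_0$. Let $S$ be the set of sites processed before. Then $F^*\subset\old\cup\bigcup_{u'\in S}\new_{u'}$, and the cluster of $b$ in $G(F^*)$ leaves $B(b,\alpha M_j/4)$. Apply Definition~\ref{def:good} to $b$ and to the pairs of $F^*$ inside $\hat Q_u$. Add the resulting sets $F'$ and $\mathcal C$ to $F^*$ and $W^*$. If (S) holds, add one stuck particle as in (S) to $Z$, and call $u$ blocked.

The procedure terminates, and (a) holds by construction. The particle added to $Z$ at $u$ lies in $B(\ell_ju,2M_j)$. Whether it is $j$-stuck depends only on the pairs inside $B(\ell_ju,4M_j)$, and no window processed later meets this ball. This proves (b).

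For (c), let $q\notin\mathcal A$ be adjacent to $\mathcal A$, and let $u$ be a site of $\mathcal R$ nearest to $q$. Then $\rho=|q-u|\in(K^2,K^2+1]$. Suppose that $u\in\mathcal U$ and $\dist(\ell_ju,Z)>22M_j$. Then $u$ has been processed and is not blocked, so (G) held at $u$. Apply it with $\nu=(q-u)/\rho$. The cell containing the resulting particle belongs to a site $u'\in\mathcal R$ with
\[
|u'-u|\leq2K_0+\sqrt d\leq K,\qquad(u'-u)\cdot\nu\geq\alpha'K_0-\sqrt d\geq1.
\]
Therefore $|q-u'|^2\leq\rho^2-2\rho+K^2<\rho^2$, contradicting the choice of $u$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
For $j=0$ every site is good, because $b$ itself is $0$-stuck. Let $j\geq1$, and assume that $M_0,\dots,M_{j-1}$ have been chosen. Write $m=M_{j-1}$ and $\ell=\ell_{j-1}$. We show that every sufficiently large $M$ can serve as $M_j$. Let $Q$ and $\Lambda=B(x_0,6M)$ be the cell and the window of the level-$j$ site in question. In the rest of the proof, sites are those of level $j-1$. Put
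\[
n=\Big\lfloor\frac{\alpha M}{8\sqrt d\,\ell}\Big\rfloor,\qquad N=\lceil\sqrt M\rceil.
\]

Take markings $\new_u$ as in Section~\ref{sec:explore} at level $j-1$, and one more independent marking $\new'$ of intensity $\lambda_{j-1}$. Their union has intensity at most $(K_1+1)\lambda_{j-1}=\lambda_j$, so we may assume that inside $\Lambda$ it is contained in $\new$. The intensity of $\old$ lies in the range required in Section~\ref{sec:explore}. The marking $\bar\old=\old\cup\bigcup_u\new_u$ has intensity in $[\lambda_0,\lambda_*]$ inside $\Lambda$. A site \emph{fails} if it is not reliable.

\medskip\noindent\underline{Three likely events.} Tile $\R^d$ by cubes of diameter $1/2$, each of which contains at most one particle. For a tile $A$ that meets $Q$, with center $a$, and for $e\in E$, let
\[
A'_e=\{w\in\R^d:\ |w-a|\leq2M-1,\ (w-a)\cdot e\geq\alpha M/2+1\}.
\]
Consider the following events.
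\begin{enumerate}
\item[(E1)] Among the sites $u$ with $\ell u\in B(x_0,3M)$, there is no $*$-connected set of at least $n/4$ sites of which at least half are exposed.
\item[(E2)] The marking $\bar\old$ is $M$-sparse in $\Lambda$.
\item[(E3)] For all $A$ and $e$ as above: if $\mathcal B_{N-1}$ occurs for $\Lambda,A,A'_e,m$ and $\bar\old$, then a path of $G(\bar\old\cup\new')$ inside $\Lambda$ joins $A$ to $A'_e$.
\end{enumerate}
By~\eqref{eq:reliable} and Lemma~\ref{lem:peierls}, by~\eqref{eq:sparse}, and by Proposition~\ref{prop:sprinkle}, the probability that one of them does not occur is at most
\[
CM^d\big(2^{-n/4}+2^{-M/4}+\mathrm e^{-\kappa(m)(N-1)}\big).
\]
This is at most $\delta_1$ for large $M$. It remains to show that the three events imply goodness.

Let $F$ and $b$ be as in Definition~\ref{def:good}. Let $W$ be the set of particles of a path of $G(F)$ from $b$, stopped when it first leaves $B(b,\alpha M/4)$. Let $q_b$ be the site whose cell contains $b$, and let $\Pi=q_b+\{-n,\dots,n\}^d$. Let $\mathcal U$ be the set of reliable sites within distance $K^2+2$ of $\Pi$. For large $M$, all their windows lie in $B(b,\alpha M/6)$. Apply Lemma~\ref{lem:explore} at level $j-1$, obtaining $F^*,W^*,Z,\mathcal R$ and $\mathcal A$. Every particle in $W^*$ is joined to $b$ by a path of $G(F^*)$ inside $\Lambda$.

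\medskip\noindent\underline{Case 1: $|Z|<N$.} We claim that $\mathcal A$ meets each of the corner cubes
\[
\Pi_\sigma=\{q\in\Pi:\ \sigma_i(q-q_b)_i\geq n/2\text{ for }1\leq i\leq d\},\qquad\sigma\in\{-1,1\}^d.
\]
Suppose that it misses $\Pi_\sigma$. The sites whose cells meet $W$ form a $*$-connected set that contains $q_b$ and leaves $\Pi$. So $\mathcal A\cap\Pi$ contains a connected set $A_0$ that joins $q_b$ to a face of $\Pi$. Let $Y$ be given by Lemma~\ref{lem:sep} for $A_0$ and $A_1=\Pi_\sigma$.

We have $|Y|\geq n/4$. Otherwise $Y$ would be contained in a box with sides shorter than $n/4$. Both $A_0$ and $A_1$ have points outside such a box, and its complement in $\Pi$ is connected because $d\geq2$. This would contradict the separation property.

By Lemma~\ref{lem:explore}(c), every site of $Y$ is exposed or lies within distance $K^2+2+22K_0$ of the set $Z/\ell$. At most $CN$ sites are of the second kind, and $CN<n/8$ for large $M$. This contradicts (E1) and proves the claim.

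Given a unit vector $\nu$, choose $\sigma$ with $\sigma_i\nu_i\geq0$ for all $i$. Since $\mathcal A$ meets $\Pi_\sigma$, there is $w\in W^*$ with
\[
(w-b)\cdot\nu\geq\ell\big(n/2-K^2-\sqrt d\big)\geq\alpha'M
\]
for large $M$. Also $|w-b|\leq2M$. Thus (G) holds with $F'=F^*$.

\medskip\noindent\underline{Case 2: some $x\in Z$ is not $j$-free for $F^*$.} This particle is $(j-1)$-stuck for $F^*$ by Lemma~\ref{lem:explore}(b), so it is $j$-stuck. Thus (S) holds with $F'=F^*$.

\medskip\noindent\underline{Case 3: $|Z|\geq N$ and every $x\in Z$ is $j$-free for $F^*$.} Let $A$ be the tile containing $b$, let $H$ be the set of edges of $G(F^*)$ inside $\Lambda$, and fix $e\in E$. For $x\in Z$, let $y_x$ be a point of $\Z^d$ nearest to $x$. For large $M$, the balls $B(y_x,3m)$ are contained in $B(b,\alpha M/4)$, and so they miss $A'_e$. They are disjoint, and at most one of them meets $A$. We check that each remaining $y_x$ is a bridge for $H$.

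Let $t=\tau_e^{F^*}(x,m)=\tau_e^{F^*}(x,M)<T$, and let $\eta_i$ be the result of pushing $x$ by $i$ steps, $0\leq i\leq t$. Since $\psi_i-\psi_{i-1}$ takes values in $\{0,1\}$, Lemma~\ref{lem:push} gives properties (a) and (b) of Definition~\ref{def:bridge}. By (E2), Lemma~\ref{lem:long} applies and provides a particle $w$ and a path from $x$ to $w$. Since $|x-b|\leq\alpha M/4$, we have $w\in A'_e$ for large $M$. Preceding this path by a path of $H$ from $b$ to $x$ gives property (c).

Hence $\mathcal B_{N-1}$ occurs. Let $F'$ consist of all pairs of $\bar\old\cup\new'$ inside $\Lambda$. By (E3), for every $e\in E$ a path of $G(F')$ inside $\Lambda$ joins $b$ to a particle $w_e$ with $|w_e-b|\leq2M$ and $(w_e-b)\cdot e\geq\alpha M/2$. For a unit vector $\nu$, choose $e\in E$ with $|e-\nu|\leq\alpha/8$. Then $(w_e-b)\cdot\nu\geq\alpha M/4\geq\alpha'M$, so (G) holds.
\end{proof}

\section{The infinite cluster}\label{sec:proof}

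\begin{proof}[Proof of Theorem~\ref{thm:main}]
We work at level $J$ and write $M=M_J$, $\ell=\ell_J$. Let $\old$ have intensity $\lambda_0$, which is at most $\lambda_J=\lambda_*-K_1\lambda_J$. Let the markings $\new_u$ be as in Section~\ref{sec:explore}, and take all markings independent of the edges of $\xi$ given $\eta$. Say that a site $u$ \emph{fails} unless
\begin{enumerate}
\item[(i)] $u$ is reliable;
\item[(ii)] $B(\ell u,2)$ contains a particle, and~\eqref{eq:jam} holds with $y=\ell u$;
\item[(iii)] every close pair inside $\hat Q_u$ is an edge of $\xi$.
\end{enumerate}
By~\eqref{eq:reliable} and Proposition~\ref{prop:jam}, under any measure that is Gibbs in $\hat Q_u$ the site fails with probability at most
\[
\delta_0/2+C(M)/z+(12M+1)^{2d}\delta.
\]
Choose $z_0$ and $\delta$ so that this is at most $\delta_0$ for $z\geq z_0$. Then Lemma~\ref{lem:peierls} applies.

Call a particle \emph{large} if its cluster in $G(\varnothing)$ has diameter greater than $\alpha M/2$. If $u$ does not fail, then $B(\ell u,2M)$ contains a large particle. Indeed, by (ii), a path of push arcs of total cost less than $T$ leads from a particle in $B(\ell u,2)$ to distance greater than $M$. Deleting its arcs of positive cost leaves at most $T$ paths of tight pairs. One of them has diameter at least $M/T-4>\alpha M/2$.

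It suffices to prove~\eqref{eq:main} for $n\geq10M$. Suppose that all clusters of $\xi$ meeting $[-n,n]^d$ are finite. Let $W$ be the set of large particles in $[-n,n]^d$. Let $\mathcal U$ be the set of non-failing sites in a cube so large that it contains all sites whose cells meet these clusters. Apply Lemma~\ref{lem:explore} with $F=\varnothing$.

By (ii), Lemma~\ref{lem:explore}(b) and Observation~\ref{obs:pigeon}, the set $Z$ is empty. By (iii) and Lemma~\ref{lem:explore}(a), the set $W^*$ is contained in the clusters of $\xi$ that meet $[-n,n]^d$. So each site of $\mathcal R$ belongs to $\mathcal U$ or fails. By Lemma~\ref{lem:explore}(c), the endpoints of all boundary edges of $\mathcal A$ are exposed.

Let $A_0=\{u\in\Z^d:\|\ell u\|_\infty\leq n-2M\}$. Every non-failing site of $A_0$ belongs to $\mathcal A$, because there is a particle of $W$ within distance $2M$ of $\ell u$. Therefore the endpoints of all boundary edges of the finite set $\mathcal A\cup A_0$ are exposed as well. Apply Lemma~\ref{lem:sep} to this set, in a cube that contains it in its interior, with $A_1$ the union of the faces of the cube. We obtain a $*$-connected set $Y$ of exposed sites that meets every ray from $A_0$ parallel to the first axis. Thus $|Y|\geq c'n^{d-1}$ for some $c'>0$. Moreover, $Y$ meets both halves of the first axis, so it contains a site on the non-negative half within distance less than $|Y|$ of the origin. By Lemma~\ref{lem:peierls}, the probability that such a set exists is at most
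\[
\sum_{k\geq c'n^{d-1}}k\,2^{-k}.
\]
This proves~\eqref{eq:main}. Letting $n\to\infty$ gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
Consider a translation-invariant Gibbs measure with activity $z<z_0$ and density $\rho$. By~\eqref{eq:V}, a given unit ball is empty with probability at least $c_0=\exp\{-z_0\mathrm e^V|B(0,1)|\}$. Add a particle at each $y\in\Z^d$ for which $B(y,1)$ is empty. The result is a random packing that is invariant under $\Z^d$ and has density at least $\rho+c_0$. Hence $\rho\leq\rho_{\rm cp}-c_0$. With $\rho_0=\rho_{\rm cp}-c_0$, a density above $\rho_0$ therefore forces $z\geq z_0$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Connections to the connectedness expansions}
The Ornstein--Zernike theory of~\cite{JKM} concerns the regime in which the pair-connectedness function is integrable, that is, in which the mean cluster size is finite. In a translation-invariant Gibbs measure covered by Theorem~\ref{thm:main}, a typical particle belongs to an infinite cluster with positive probability. For hard spheres with shells of any thickness, the integrable regime must therefore end strictly before close packing. This is the qualitative behavior presupposed when the formalism of~\cite{CDF} is used to compute a threshold. Our result does not relate this threshold to freezing, and it does not show that the Gibbs measure is non-unique.

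\subsection{Connections to earlier methods}
The idea of joining clusters by moving particles, at a cost that does not depend on the activity, is due to Magazinov~\cite{Mag}. He combines it with the structure of nearly optimal disk packings and with planar crossing arguments. Neither is available in general dimension. In particular, the contact graph of a packing can consist of several interpenetrating infinite components, as it does for the lattices $D_d^+$ with even $d\geq10$. We know no way to exclude this for densest packings. For this reason, Definition~\ref{def:good} asks that every large cluster can be continued, and it says nothing about local uniqueness.

Displacements that propagate along chains of near-contacts are familiar from Richthammer's proof of translation invariance in the plane~\cite{Ric} and from event-chain algorithms~\cite{BKW}. Proposition~\ref{prop:sprinkle} follows the comparison of pivotal events by Aizenman and Grimmett~\cite{AG}. The use of a fresh marking for each renormalized site is borrowed from Grimmett and Marstrand~\cite{GM}. The ingredients specific to this paper are the directed jamming chains of Section~\ref{sec:push} and the induction that alternates between growth and stuck particles.

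\subsection{Open questions}
The scales in Proposition~\ref{prop:good} grow very quickly, and the resulting value of $z_0(\eps)$ is enormous. It would be interesting to know the true order of the threshold as $\eps\to0$. We do not prove that a single critical activity separates the two regimes, nor that the infinite cluster is unique. Finally, inequality~\eqref{eq:arc} uses that the cores are Euclidean balls, and we do not know whether Theorem~\ref{thm:main} holds for hard particles of arbitrary shape.

\begin{thebibliography}{99}
\bibitem{AG} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991), 817--835.
\bibitem{Ari} D.~Aristoff. Percolation of hard disks. \emph{J. Appl. Probab.} 51 (2014), 235--246.
\bibitem{BKW} E.~P.~Bernard, W.~Krauth and D.~B.~Wilson. Event-chain Monte Carlo algorithms for hard-sphere systems. \emph{Phys. Rev. E} 80 (2009), 056704.
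\bibitem{BLRW} L.~Bowen, R.~Lyons, C.~Radin and P.~Winkler. A solidification phenomenon in random packings. \emph{SIAM J. Math. Anal.} 38 (2006), 1075--1089.
\bibitem{BSGW} A.~L.~R.~Bug, S.~A.~Safran, G.~S.~Grest and I.~Webman. Do interactions raise or lower a percolation threshold? \emph{Phys. Rev. Lett.} 55 (1985), 1896--1899.
\bibitem{CDF} A.~Coniglio, U.~De~Angelis and A.~Forlani. Pair connectedness and cluster size. \emph{J. Phys. A} 10 (1977), 1123--1139.
\bibitem{Der} D.~Dereudre. Introduction to the theory of Gibbs point processes. In \emph{Stochastic Geometry}, Lecture Notes in Math. 2237, Springer, 2019, 181--229.
\bibitem{GM} G.~R.~Grimmett and J.~M.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London A} 430 (1990), 439--457.
\bibitem{Jan} S.~Jansen. Continuum percolation for Gibbsian point processes with attractive interactions. \emph{Electron. J. Probab.} 21 (2016). arXiv:1208.1223.
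\bibitem{JKM} S.~Jansen, L.~Kolesnikov and K.~Matzke. The direct-connectedness function in the random connection model. arXiv:2010.03826.
\bibitem{Mag} A.~Magazinov. On percolation of two-dimensional hard disks. \emph{Comm. Math. Phys.} 364 (2018), 1--43.
\bibitem{Mur} M.~G.~M\"urmann. Equilibrium distributions of physical clusters. \emph{Comm. Math. Phys.} 45 (1975), 233--246.
\bibitem{PY} E.~Pechersky and A.~Yambartsev. Percolation properties of the non-ideal gas. \emph{J. Stat. Phys.} 137 (2009), 501--520.
\bibitem{Ric} T.~Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.} 274 (2007), 81--122.
\bibitem{Rue} D.~Ruelle. Superstable interactions in classical statistical mechanics. \emph{Comm. Math. Phys.} 18 (1970), 127--159.
\bibitem{Stu} K.~Stucki. Continuum percolation for Gibbs point processes. \emph{Electron. Commun. Probab.} 18 (2013). arXiv:1305.0492.
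\bibitem{Tim} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013), 475--480.
\bibitem{Tor} S.~Torquato. \emph{Random Heterogeneous Materials}. Springer, 2002.
\end{thebibliography}

\end{document}
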